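\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=22truemm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Tz}{\mathbb T}
\newcommand{\dF}{\partial_{\mathrm F}}

\begin{document}

\title{Selfless boundaries for C*-simple groups, and pureness beyond C*-simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the reduced crossed product of the Furstenberg boundary of every nontrivial countable C*-simple group is purely infinite, and hence selfless. We also show that a reduced group C*-algebra with a unique trace need not be pure.
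\end{abstract}

\maketitle
\setlength{\parindent}{0cm}\setlength{\parskip}{0.25cm}

\section{Introduction}

Bruce and Geffen have shown that Thompson's group $F$ is C*-selfless \cite{BG}. This is one case of the problem of whether every nontrivial countable C*-simple group is C*-selfless \cite[Problem~XCI]{STW}. That problem has two close relatives. One may replace $C^*_\lambda(G)$ by the crossed product of the Furstenberg boundary $\dF G$, which is simple exactly when $C^*_\lambda(G)$ is. One may also weaken C*-simplicity to uniqueness of the trace, and ask for pureness. We settle both.

\begin{theorem}\label{thm:boundary}
For a nontrivial countable group $G$, the following are equivalent.
\begin{enumerate}[(i),nosep]
\item $G$ is C*-simple.
\item $C(\dF G)\rtimes_rG$ is simple and purely infinite.
\item $G$ has a free boundary action on the Cantor set whose reduced crossed product is simple and purely infinite.
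\end{enumerate}
The algebras in {\rm(ii)} and {\rm(iii)} are then selfless with respect to every state.
\end{theorem}

\begin{theorem}\label{thm:corner}
For every countable group $H$, there are a countable group $G$ with trivial amenable radical, a projection $p\in\Cz[G]$, and unital $*$-homomorphisms
\[
C^*_\lambda(H)\xrightarrow{\ \iota\ }pC^*_\lambda(G)p\xrightarrow{\ \rho\ }C^*_\lambda(H),
\qquad \rho\circ\iota=\mathrm{id}.
\]
If $H$ is finitely generated, so is $G$. In particular, there is a finitely generated group $G$ such that $C^*_\lambda(G)$ has a unique tracial state, while its Cuntz semigroup is neither almost unperforated nor almost divisible.
\end{theorem}

We do not solve Problem~XCI itself. The algebras in Theorem~\ref{thm:boundary} contain $C^*_\lambda(G)$ properly, and the groups in Theorem~\ref{thm:corner} are not C*-simple. Nor do we decide whether $F$ is exact, which is left open in \cite{BG}.

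\subsection*{Boundary actions and pure infiniteness}
Selflessness, introduced by Robert \cite{Robert}, has a tracial and a nontracial form. For infinite-dimensional simple unital monotracial C*-algebras, selflessness with respect to the trace is equivalent to strict comparison by that trace \cite{RobertComparison}. With respect to a nontracial state, it is equivalent to being simple and purely infinite; see \cite{Ozawa} and the introduction of \cite{RobertComparison}. Theorem~\ref{thm:boundary} is thus the nontracial counterpart of Problem~XCI.

Earlier results on pure infiniteness of boundary crossed products use additional dynamical hypotheses. One group of results rests on strong contraction properties. It includes the work of Laca and Spielberg on extremely proximal actions \cite{LS}, of Anantharaman-Delaroche on locally contracting groupoids \cite{AD}, and of Jolissaint and Robertson on filling actions \cite{JR}. Extreme boundaries also underlie selflessness theorems of Ozawa \cite{Ozawa} and Arimoto \cite{Arimoto}.

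A second group rests on amenability of the action. Gardella, Geffen, Kranz, and Naryshkin treated groups with paradoxical towers \cite{GGKN}. Elek and Tim\'ar recently proved dynamical comparison for all free minimal amenable Cantor actions of nonamenable groups \cite{ET}. Their theorem is the closest earlier result: passing to metrisable factors, it gives Theorem~\ref{thm:boundary} for exact groups.

Theorem~\ref{thm:boundary} needs neither kind of hypothesis. For example, it applies to $F$, which is C*-simple by \cite{OpenAI,LBMB}. This group is not known to be exact, and it has no faithful extreme boundary, since it has no nonabelian free subgroup \cite{BS}.

Theorem~\ref{thm:boundary} follows from a statement about arbitrary minimal actions on Stonean spaces. We write $X\prec V$ if $X$ has a finite clopen partition whose pieces can be translated to pairwise disjoint subsets of $V$.

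\begin{theorem}\label{thm:comparison}
Let a countable group $G$ act minimally on a Stonean space $X$ with no invariant probability measure. Then $X\prec V$ for every nonempty clopen set $V\subseteq X$. If the action is free, then $C(X)\rtimes_rG$ is simple and purely infinite.
\end{theorem}

The first assertion is false for the Cantor set, by examples of Boldrini and Prasad \cite{BP}. We also obtain the following complement to the work of R\o rdam and Sierakowski \cite{RS}.

\begin{corollary}\label{cor:Roe}
A countable group $G$ is nonamenable if and only if every simple quotient of its uniform Roe algebra $\ell^\infty(G)\rtimes_rG$ is purely infinite.
\end{corollary}

\subsection*{Pureness and the amenable radical}
Thiel asked whether $C^*_\lambda(G)$ is pure for every nonamenable group $G$. Bell gave a negative answer using the wreath products $(\Zz/2\Zz)\wr\Gamma$, and asked for a group-theoretic characterisation of pureness \cite{Bell}. In his examples, the obstruction comes from an infinite abelian normal subgroup. On the other hand, triviality of the amenable radical suffices for selflessness, and so for pureness, among nontrivial linear groups \cite{Vig}. Theorem~\ref{thm:corner} shows that it does not suffice in general. Indeed, any failure of comparison in any reduced group C*-algebra of a countable group recurs for a group with trivial amenable radical.

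Our groups are subgroups of Le Boudec's groups with almost prescribed local action \cite{LeBoudec}, which gave the first groups with trivial amenable radical that are not C*-simple. As in \cite{Bell} and the earlier \cite[Proposition~3.7]{BBLS}, we find the obstruction in a representation supported on a discrete orbit.

\subsection*{Outline of the proof of Theorem~\ref{thm:boundary}}
Without an invariant measure, the orbits expand uniformly. Together with minimality, this gives a bipartite graph from $X$ to $V$ that satisfies Hall's condition with a factor of two (Lemma~\ref{lem:expansion}). We match points in stages, using increasingly sparse clopen sets and preserving Hall's condition at every stage (Proposition~\ref{prop:matching}).

This induction is due to Marks and Unger \cite{MU}, who used it to construct Baire measurable matchings. Here it can be carried out with clopen sets, because only sets of bounded size can violate Hall's condition at a given stage, and because fixed point sets are clopen. The result is a matching on a dense open set. In a Stonean space, taking closures extends it to all of $X$. The passage from comparison to pure infiniteness is the usual one; compare \cite{RS,Ma}.

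\subsection*{Outline of the proof of Theorem~\ref{thm:corner}}
We let $G$ act on a tree whose branches at the root form three families. A copy of $S_3$ in $G$ permutes these families, and each transposition fixes one family pointwise. We twist the permutation representation on the vertices by the sign of the local action, and tensor it with the regular representation of a quotient $H$ of $G$. This representation is induced from a locally finite subgroup, so it extends to $C^*_\lambda(G)$. The sign projection $p\in\Cz[S_3]$ annihilates every vertex except the root. Compression by $p$ therefore gives the retraction $\rho$.

\subsection*{Declaration on the use of AI}
This paper was written by the language model Claude.

\section{Preliminaries}

\subsection{Stonean spaces and boundaries}\label{subsec:boundaries}
A compact Hausdorff space is \emph{Stonean} if the closure of every open set is open. In such a space, disjoint open sets have disjoint closures. By Frol\'ik's theorem \cite{Frolik}, the fixed point set $\Fix(g)$ of a homeomorphism $g$ of a Stonean space is clopen.

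A \emph{$G$-boundary} is a minimal, strongly proximal compact $G$-space. Factors of boundaries are boundaries, and a boundary with more than one point has no invariant probability measure. We use the following results of Kalantar and Kennedy \cite{KK} and of Breuillard, Kalantar, Kennedy, and Ozawa \cite{BKKO}.
\begin{enumerate}[(a),nosep]
\item The universal boundary $\dF G$ is Stonean.
\item $G$ is C*-simple if and only if it acts freely on $\dF G$, if and only if $C(X)\rtimes_rG$ is simple for some $G$-boundary $X$.
\item $C^*_\lambda(G)$ has a unique tracial state if and only if $G$ has trivial amenable radical.
\end{enumerate}

\subsection{Pure infiniteness and selflessness}
A unital C*-algebra $B\ne\Cz$ is simple and purely infinite if and only if, for every nonzero $b\in B_+$, there is $z\in B$ with $z^*bz=1$. Ozawa proved that such an algebra is selfless with respect to every state \cite{Ozawa}.

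\subsection{Pureness}\label{subsec:pure}
The Cuntz semigroup $\Cu(D)$ is \emph{almost unperforated} if $(k+1)x\leq ky$ for some $k\geq1$ implies $x\leq y$. It is \emph{almost divisible} if, whenever $x'\ll x$ and $k\geq1$, there is $z$ with $kz\leq x$ and $x'\leq(k+1)z$. The algebra $D$ is \emph{pure} if both conditions hold \cite{APTV}. For a projection $p\in D$, we have $[p]\ll[p]$. Moreover, the inclusion of $pDp$ identifies $\Cu(pDp)$, as an ordered monoid, with a downward closed submonoid of $\Cu(D)$.

\section{From Hall's condition to pure infiniteness}

In Subsections~\ref{subsec:expansion} and~\ref{subsec:matching}, the action $G\curvearrowright X$ is as in Theorem~\ref{thm:comparison}, and $V\subseteq X$ is a fixed nonempty clopen set.

\subsection{Expansion and sparse sets}\label{subsec:expansion}

\begin{lemma}\label{lem:expansion}
There is a finite symmetric set $T\subseteq G$, containing $1$, such that $|TE\cap V|\geq2|E|$ for every finite set $E\subseteq X$.
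\end{lemma}

\begin{proof}
Suppose that, for every finite $S\subseteq G$ containing $1$ and every $\varepsilon>0$, some nonempty finite $E\subseteq X$ satisfies $|SE|<(1+\varepsilon)|E|$. Then $|sE\mathbin{\triangle}E|<2\varepsilon|E|$ for $s\in S$. A weak$^*$ cluster point of the uniform measures on these sets is invariant, contrary to assumption.

Hence there are $S$ and $\varepsilon>0$ such that $|S^mE|\geq(1+\varepsilon)^m|E|$ for all finite $E$ and all $m$. By minimality and compactness, there is a finite $R\subseteq G$ such that each $x\in X$ has some $r_x\in R$ with $r_xx\in V$. The map $x\mapsto r_xx$ is at most $|R|$-to-one. Therefore
\[
|RS^mE\cap V|\geq(1+\varepsilon)^m|E|/|R|.
\]
Choose $m$ with $(1+\varepsilon)^m\geq2|R|$, and let $T$ be a finite symmetric set containing $RS^m\cup\{1\}$.
\end{proof}

Fix such a set $T$, and put $N(E)=TE\cap V$. Call distinct points $x,x'\in X$ \emph{adjacent} if $N(\{x\})$ meets $N(\{x'\})$. Let $d$ be the resulting graph distance, with values in $\{0,1,\ldots,\infty\}$. For finite subsets of $X$, connectedness will refer to this graph. Note that $d(x,x')\leq m$ implies $x'\in T^{2m}x$.

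\begin{lemma}\label{lem:sparse}
There are clopen sets $A_1,A_2,\ldots\subseteq X$ with dense union such that, for every $n\geq1$ and every nonempty finite connected $E\subseteq X$,
\begin{equation}\label{eq:sparse}
\bigl|\{a\in A_n:d(a,E)\leq1\}\bigr|\leq\max\bigl\{1,\,2^{-n-1}|E|\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x_1,x_2,\ldots$ enumerate one orbit, which is dense. Fix $n$, and put $r=2^{n+1}$. For each $g\in G$, the point $x_n$ has a clopen neighbourhood that is either contained in $\Fix(g)$ or disjoint from its own $g$-translate. When $gx_n=x_n$, this is Frol\'ik's theorem. Intersect these neighbourhoods over $g\in T^{4r+4}$ to obtain $A_n$. Distinct points of $A_n$ are then at distance greater than $2r+2$.

Suppose that $k\geq2$ points of $A_n$ lie within distance one of $E$. For each of them, choose a point of $E$ within distance one. The chosen points have mutual distances greater than $2r$, so the balls of radius $r$ around them are disjoint. The connected set $E$ contains the centre of each ball and a point outside it, so it meets each ball in at least $r$ points. Thus $kr\leq|E|$.
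\end{proof}

\subsection{A matching on a dense open set}\label{subsec:matching}

The next proof is the induction of \cite[Theorem~1.3]{MU}, in a one-sided form and with clopen sets in place of Borel sets.

\begin{proposition}\label{prop:matching}
There are pairwise disjoint open sets $O_t\subseteq X$, indexed by $t\in T$, with dense union, such that the sets $tO_t$ are pairwise disjoint subsets of $V$.
\end{proposition}

\begin{proof}
Put $X_0=X$ and $V_0=V$. At stage $n\geq1$, we set $D_n=A_n\cap X_{n-1}$ and construct a locally constant function $t_n\colon D_n\to T$ such that $f_n(x)=t_n(x)x$ is an injection of $D_n$ into $V_{n-1}$. The sets
\[
X_n=X_{n-1}\setminus D_n,\qquad V_n=V_{n-1}\setminus f_n(D_n)
\]
are then clopen. We maintain Hall's condition
\begin{equation}\label{eq:Hall}
|N(E)\cap V_n|\geq|E|\qquad\text{for every finite }E\subseteq X_n.
\end{equation}
For $n=0$, this follows from Lemma~\ref{lem:expansion}. Assume that it holds at stage $n-1$.

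\emph{Step 1: a locally constant choice of partners.}
For $x\in D_n$, call $y\in N(\{x\})\cap V_{n-1}$ \emph{admissible} if
\[
\bigl|(N(E)\cap V_{n-1})\setminus\{y\}\bigr|\geq|E|
\]
for every connected $E\subseteq X_{n-1}\setminus\{x\}$ with $|E|<2n$ and $y\in N(E)$. Each set $N(\{x'\})$ is finite, so the marriage theorem for infinite families gives an injection $f\colon X_{n-1}\to V_{n-1}$ with $f(x')\in N(\{x'\})$ for all $x'$. The point $f(x)$ is admissible for $x$.

Order $T$, and let $t_n(x)$ be the first $t\in T$ for which $tx$ is admissible. Every set $E$ in the definition of admissibility lies within distance $2n$ of $x$. Hence $t_n(x)$ is determined by which of the conditions
\[
gx=g'x,\qquad gx\in X_{n-1},\qquad gx\in V_{n-1},\qquad gx\in V
\]
hold, for $g,g'$ in the finite set $T^{4n+1}$. Each condition defines a clopen subset of $X$, the first by Frol\'ik's theorem. Thus $t_n$ is locally constant.

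Applying \eqref{eq:sparse} to singletons shows that distinct points of $A_n$ are not adjacent. Therefore $f_n$ is injective.

\emph{Step 2: preservation of Hall's condition.}
Distinct connected components of a finite set have disjoint images under $N$. It therefore suffices to prove \eqref{eq:Hall} for nonempty connected $E\subseteq X_n$. Every point of $N(E)\setminus V_n$ has the form $f_j(a)$, where $j\leq n$, $a\in A_j$, and $d(a,E)\leq1$. Lemma~\ref{lem:expansion} and \eqref{eq:sparse} give
\[
|N(E)\cap V_n|\geq2|E|-\sum_{j=1}^n\bigl(1+2^{-j-1}|E|\bigr)\geq\tfrac32|E|-n.
\]
This proves \eqref{eq:Hall} when $|E|\geq2n$.

Suppose that $|E|<2n$. Then $2^{-n-1}|E|\leq1$, so by \eqref{eq:sparse} the set $N(E)$ contains at most one point of $f_n(D_n)$. If it contains none, use the inductive hypothesis. If it contains $f_n(x)$, then $x\notin E$, because $E\cap D_n=\varnothing$. In this case \eqref{eq:Hall} follows from the admissibility of $f_n(x)$.

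\emph{Step 3: conclusion.}
Put $O_t=\bigcup_n\{x\in D_n:t_n(x)=t\}$. These sets are open and pairwise disjoint, and their union is the dense set $\bigcup_nD_n=\bigcup_nA_n$. The maps $f_n$ are injective and have pairwise disjoint ranges in $V$. Hence the sets $tO_t$ are pairwise disjoint subsets of $V$.
\end{proof}

\subsection{Proof of pure infiniteness}

We include the following standard argument for completeness.

\begin{lemma}\label{lem:pi}
Let a nontrivial group $G$ act freely on a totally disconnected compact Hausdorff space $Y$. If $Y\prec V$ for every nonempty clopen $V\subseteq Y$, then $C(Y)\rtimes_rG$ is simple and purely infinite.
\end{lemma}

\begin{proof}
Write $u_g$ for the canonical unitaries and $\mathbb E$ for the faithful conditional expectation onto $C(Y)$. Let $b$ be a nonzero positive element. After rescaling, $\mathbb E(b)(y)=1$ for some $y\in Y$. Choose a finite sum $c=\sum_{g\in S}c_gu_g$, with $1\in S$, such that $\|b-c\|<1/4$. Then $|c_1(y)-1|<1/4$.

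By freeness, $y$ has a clopen neighbourhood $V$ on which $|c_1-1|<1/4$ and such that $gV\cap V=\varnothing$ for $g\in S\setminus\{1\}$. Thus $1_Vc1_V=c_11_V$, and
\[
\|1_Vb1_V-1_V\|<1/2.
\]
Choose a finite clopen partition $Y=\bigsqcup_iY_i$ and elements $g_i\in G$ such that the $g_iY_i$ are pairwise disjoint subsets of $V$. The element $v=\sum_iu_{g_i}1_{Y_i}$ satisfies $v^*v=1$ and $1_Vv=v$. Hence $\|v^*bv-1\|<1/2$, and $z=v(v^*bv)^{-1/2}$ satisfies $z^*bz=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Take the sets $O_t$ from Proposition~\ref{prop:matching}. Since $X$ is Stonean, their closures are clopen and pairwise disjoint. These closures cover $X$, because $T$ is finite and $\bigcup_tO_t$ is dense. In the same way, the sets $t\overline{O_t}=\overline{tO_t}$ are pairwise disjoint, and they lie in the closed set $V$. Thus $X\prec V$.

The group $G$ is nontrivial, as there is no invariant measure. The second assertion now follows from Lemma~\ref{lem:pi}.
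\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Each of (ii) and (iii) implies (i), by Subsection~\ref{subsec:boundaries}(b).

Assume (i). Then $X=\dF G$ is a free minimal Stonean $G$-space. It has more than one point, and so has no invariant probability measure. Theorem~\ref{thm:comparison} gives (ii).

For (iii), use freeness and compactness to choose, for each $g\ne1$, a finite partition of $X$ into clopen sets $W$ with $gW\cap W=\varnothing$. Let $\mathcal B_0$ be the countable $G$-invariant Boolean algebra generated by these sets. Given $\mathcal B_n$, choose for each nonempty $V\in\mathcal B_n$ a partition witnessing $X\prec V$. Let $\mathcal B_{n+1}$ be the $G$-invariant Boolean algebra generated by $\mathcal B_n$ and these partitions.

The Stone space $Y$ of $\bigcup_n\mathcal B_n$ is a metrisable factor of $X$, and hence a $G$-boundary. By construction, the action on $Y$ is free, and $Y\prec V$ for every nonempty clopen $V\subseteq Y$. Since $G$ is infinite and the action is free and minimal, $Y$ has no isolated points. It is therefore a Cantor set, and Lemma~\ref{lem:pi} gives (iii). The final assertion is Ozawa's theorem.
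\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Roe}]
Let $Q$ be a simple quotient of $\ell^\infty(G)\rtimes_rG$. The image of $\ell^\infty(G)=C(\beta G)$ in $Q$ is $C(M)$, for a nonempty closed invariant set $M\subseteq\beta G$. The action on $\beta G$ is free. By \cite[Theorem~1]{AS}, every ideal of the full crossed product $C(M)\rtimes G$ that meets $C(M)$ trivially is contained in the kernel of the regular representation. Thus $Q$ surjects onto $C(M)\rtimes_rG$. By simplicity, this map is an isomorphism, and $M$ is minimal.

A minimal subset of $\beta G$ is a minimal left ideal. It therefore contains an idempotent $e$, and $x\mapsto xe$ is a continuous retraction of $\beta G$ onto it. Retracts of Stonean spaces are Stonean, so $M$ is Stonean.

An invariant probability measure on $M$ gives an invariant mean on $G$. Hence, if $G$ is nonamenable, Theorem~\ref{thm:comparison} shows that $Q$ is purely infinite. If $G$ is amenable, then $M$ has an invariant probability measure, so $Q$ has a tracial state and is not purely infinite.
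\end{proof}

\section{Sign projections and the failure of pureness}

\subsection{A group acting on a tree}

Fix a countable group $H$, and let $S_3\times H$ act on $\Omega=\{1,2,3\}\times H$ by $(s,h)(i,k)=(s(i),hk)$. Let $W$ be the free product of copies of $\Zz/2\Zz$ with generating involutions $\omega\in\Omega$. Its Cayley graph is a tree $\mathcal T$, with edges $\{v,v\omega\}$. We write $o$ for the identity of $W$, regarded as the root of $\mathcal T$.

For an automorphism $g$ of $\mathcal T$ and a vertex $v$, define the \emph{local permutation} $\sigma(g,v)$ of $\Omega$ by $g(v\omega)=g(v)\,\sigma(g,v)(\omega)$. Then
\begin{equation}\label{eq:cocycle}
\sigma(gg',v)=\sigma(g,g'v)\,\sigma(g',v),\qquad
\sigma(g,v)(\omega)=\sigma(g,v\omega)(\omega).
\end{equation}

The group $W$ acts on $\mathcal T$ by left translations, with trivial local permutations. Each $\kappa\in A_3\times H$ acts by the automorphism of $W$ that permutes the generators according to $\kappa$. All local permutations of this automorphism equal $\kappa$. Let $r$ be the automorphism given by the cycle $(1\,2\,3)$.

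Let $W_i$ be the set of reduced words whose first letter lies in $\{i\}\times H$. Define an automorphism $t$ of $\mathcal T$ by
\[
t(v)=\begin{cases}
r(v),&v\in W_1,\\
r^{-1}(v),&v\in W_2,\\
v,&v\in W_3\cup\{o\}.
\end{cases}
\]
Its local permutation is $(1\,2)$ at $o$. On $W_1$, $W_2$, and $W_3$, it is $(1\,2\,3)$, $(1\,3\,2)$, and $1$, respectively. Put
\[
G=\langle W,H,r,t\rangle\leq\operatorname{Aut}(\mathcal T).
\]
Since $A_3\times H$ is transitive on $\Omega$, the group $G$ is generated by $H$, $r$, $t$, and one element of $\Omega$. Thus $G$ is countable, and it is finitely generated if $H$ is.

All local permutations of elements of $G$ lie in $S_3\times H$. By the second identity in \eqref{eq:cocycle}, the $H$-component of $\sigma(g,v)$ is the same at adjacent vertices, and hence at all vertices. By the first identity, it defines a homomorphism $\eta\colon G\to H$. This homomorphism is the identity on $H$ and is trivial on $W$, $r$, and $t$.

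\begin{lemma}\label{lem:radical}
The group $G$ has trivial amenable radical.
\end{lemma}

\begin{proof}
We give the standard argument for actions on trees. Subdivide the edges, so that there are no inversions. The subgroup $W$ preserves no proper nonempty subtree, and all of its orbits on the set of ends are infinite.

Let $M\ne\{1\}$ be a normal subgroup of $G$. If every element of $M$ fixes a vertex, then $M$ either fixes a vertex or fixes a unique end \cite{Tits}. The fixed subtree or this end is $G$-invariant. The first case forces $M=\{1\}$, and the second is impossible.

Hence $M$ contains a hyperbolic element $g$. By B.~H.~Neumann's separation lemma, some $w\in W$ moves the two ends of its axis to a disjoint pair. By ping-pong, sufficiently high powers of $g$ and $wgw^{-1}$ generate a nonabelian free group. Thus $M$ is nonamenable.
\end{proof}

\begin{lemma}\label{lem:locfin}
The subgroup $L=\{g\in G:g(o)=o,\ \eta(g)=1\}$ is locally finite.
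\end{lemma}

\begin{proof}
An element of $L$ preserves the sequence of $H$-coordinates of each reduced word. Hence all $L$-orbits of vertices are finite.

Let $L_0\leq L$ have a finite symmetric generating set. By \eqref{eq:cocycle} and the description of the generators of $G$, each element of this set has local permutation outside $A_3$ at only finitely many vertices. Choose a finite $L$-invariant subtree $D$ containing $o$ and all these vertices. Then \eqref{eq:cocycle} gives $\sigma(g,v)\in A_3$ for all $g\in L_0$ and $v\notin D$.

The group $L_0$ acts on the finite set $D\times\{1,2,3\}$ by $g(v,i)=(gv,\sigma(g,v)i)$. Suppose that $g$ acts trivially. Then $\sigma(g,v)=1$ for $v\in D$. If $\sigma(g,v)=1$ and $v\omega\notin D$, then $\sigma(g,v\omega)$ is an element of $A_3$ fixing $\omega$, and so is trivial. By induction on the distance from $D$, all local permutations of $g$ are trivial. Since $g(o)=o$, we obtain $g=1$. Thus $L_0$ is finite.
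\end{proof}

\subsection{A representation isolating the root}

Let $\varepsilon(g,v)\in\{\pm1\}$ be the sign of the $S_3$-component of $\sigma(g,v)$. By \eqref{eq:cocycle}, the formula
\begin{equation}\label{eq:rep}
\pi(g)(\delta_v\otimes\delta_h)=\varepsilon(g,v)\,\delta_{gv}\otimes\delta_{\eta(g)h}
\end{equation}
defines a unitary representation of $G$ on $\ell^2(W)\otimes\ell^2(H)$. The underlying action on $W\times H$ is transitive, and the stabiliser of $(o,1)$ is $L$. Thus $\pi$ is induced from the character $\varepsilon(\cdot,o)$ of $L$.

By Lemma~\ref{lem:locfin}, $L$ is amenable, so this character is weakly contained in $\lambda_L$. Induction preserves weak containment. Therefore $\pi$ extends to a representation of $C^*_\lambda(G)$.

Identify $\{1,2,3\}\times W_1$ with $W\setminus\{o\}$ by $(i,v)\mapsto r^{i-1}(v)$. In these coordinates, $r$ and $t$ act on the first factor alone, as $(1\,2\,3)$ and $(1\,2)$. Hence $\Sigma=\langle r,t\rangle$ is isomorphic to $S_3$ through $s\mapsto\sigma(s,o)$. The subgroup $H$ commutes with $r$ and preserves each $W_i$, so it commutes with $\Sigma$. Define the projection
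\[
p=\frac16\sum_{s\in\Sigma}\sgn(s)\lambda_s\in\Cz[G].
\]

\begin{lemma}\label{lem:root}
The operator $\pi(p)$ is the projection onto $\delta_o\otimes\ell^2(H)$.
\end{lemma}

\begin{proof}
Each $s\in\Sigma$ acts on $\delta_o\otimes\ell^2(H)$ as the scalar $\sgn(s)$. Thus $\pi(p)$ is the identity on this subspace.

Let $v\ne o$. One of the transpositions $s\in\{t,\,rtr^{-1},\,r^2tr^{-2}\}$ fixes $v$ and has trivial local permutation at $v$. Hence $\pi(s)$ fixes $\delta_v\otimes\delta_h$ for every $h\in H$. Since $p\lambda_s=-p$, it follows that $\pi(p)(\delta_v\otimes\delta_h)=0$.
\end{proof}

\subsection{Proof of the failure of pureness}

\begin{proof}[Proof of Theorem~\ref{thm:corner}]
The group $G$ has trivial amenable radical by Lemma~\ref{lem:radical}. So $A=C^*_\lambda(G)$ has a unique tracial state, by Subsection~\ref{subsec:boundaries}(c).

The projection $p$ commutes with $C^*_\lambda(H)\subseteq A$, so $\iota(a)=pa$ defines a unital $*$-homomorphism into $pAp$. By Lemma~\ref{lem:root}, restricting $\pi$ gives a unital representation $\rho$ of $pAp$ on $\delta_o\otimes\ell^2(H)\cong\ell^2(H)$. Formula \eqref{eq:rep} gives
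\[
\rho(p\lambda_gp)=
\begin{cases}
\varepsilon(g,o)\,\lambda_H(\eta(g)),&g(o)=o,\\
0,&g(o)\ne o.
\end{cases}
\]
Thus $\rho$ takes values in $C^*_\lambda(H)$, and $\rho\circ\iota=\mathrm{id}$.

For the last assertion, take $H=\Zz^4$, so that $C^*_\lambda(H)=C(\Tz^4)$.

\emph{Failure of almost divisibility.}
Suppose that $2z\leq[p]\leq3z$ in $\Cu(A)$. By Subsection~\ref{subsec:pure}, $z$ belongs to $\Cu(pAp)$, and the inequalities hold there. Apply $\rho$, followed by a point evaluation. We obtain $m\in\{0,1,\ldots,\infty\}$ with $2m\leq1\leq3m$, which is impossible.

\emph{Failure of almost unperforation.}
We use Villadsen's Euler class obstruction \cite{Villadsen}. Let $e_1,\ldots,e_4$ be a basis of $H^1(\Tz^4;\Zz)$, and let $\zeta$ be a line bundle with first Chern class $e_1e_2+e_3e_4$. The Euler class of $\zeta\oplus\zeta$ is $2e_1e_2e_3e_4\ne0$, so this bundle has no nowhere vanishing section. Let $x,y\in\Cu(C(\Tz^4))$ be the classes of the trivial line bundle and of $\zeta\oplus\zeta$. Then $x\not\leq y$.

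On the other hand, a complex vector bundle of rank six over a four-dimensional finite complex has a trivial summand of rank four. Hence $4x\leq3y$, and so $4\iota(x)\leq3\iota(y)$ in $\Cu(A)$. If $\Cu(A)$ were almost unperforated, then $\iota(x)\leq\iota(y)$ would hold in $\Cu(A)$, and therefore in $\Cu(pAp)$. Applying $\rho$ would give $x\leq y$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} C. Anantharaman-Delaroche, \emph{Purely infinite C*-algebras arising from dynamical systems}, Bull. Soc. Math. France \textbf{125} (1997), 199--225.

\bibitem{APTV} R. Antoine, F. Perera, H. Thiel and E. Vilalta, \emph{Pure C*-algebras}, arXiv:2406.11052.

\bibitem{AS} R. J. Archbold and J. S. Spielberg, \emph{Topologically free actions and ideals in discrete C*-dynamical systems}, Proc. Edinburgh Math. Soc. (2) \textbf{37} (1994), 119--124.

\bibitem{Arimoto} R. Arimoto, \emph{C*-selflessness of groups of homeomorphisms}, arXiv:2609.29399.

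\bibitem{Bell} J. Bell, \emph{Nonamenable groups whose reduced group C*-algebras are not pure}, arXiv:2609.10653.

\bibitem{BP} P. Boldrini and A. Prasad, \emph{Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{C*-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{BS} M. G. Brin and C. C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. \textbf{79} (1985), 485--498.

\bibitem{BBLS} K. A. Brix, C. Bruce, K. Li and E. Scarparo, \emph{Maximal ideals of reduced group C*-algebras and Thompson's groups}, Trans. Amer. Math. Soc. \textbf{379} (2026), 4307--4321.

\bibitem{BG} C. Bruce and S. Geffen, \emph{C*-selflessness and $\mathcal Z$-stability for Thompson's group $F$}, arXiv:2610.28473.

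\bibitem{ET} G. Elek and \'A. Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem{Frolik} Z. Frol\'ik, \emph{Maps of extremally disconnected spaces, theory of types, and applications}, in General Topology and its Relations to Modern Analysis and Algebra (Kanpur, 1968), Academia, Prague, 1971, 131--142.

\bibitem{GGKN} E. Gardella, S. Geffen, J. Kranz and P. Naryshkin, \emph{Classifiability of crossed products by nonamenable groups}, J. Reine Angew. Math. \textbf{797} (2023), 285--312.

\bibitem{JR} P. Jolissaint and G. Robertson, \emph{Simple purely infinite C*-algebras and $n$-filling actions}, J. Funct. Anal. \textbf{175} (2000), 197--213.

\bibitem{KK} M. Kalantar and M. Kennedy, \emph{Boundaries of reduced C*-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{LS} M. Laca and J. Spielberg, \emph{Purely infinite C*-algebras from boundary actions of discrete groups}, J. Reine Angew. Math. \textbf{480} (1996), 125--139.

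\bibitem{LeBoudec} A. Le Boudec, \emph{C*-simplicity and the amenable radical}, Invent. Math. \textbf{209} (2017), 159--174.

\bibitem{LBMB} A. Le Boudec and N. Matte Bon, \emph{Subgroup dynamics and C*-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 557--602.

\bibitem{Ma} X. Ma, \emph{Purely infinite locally compact Hausdorff \'etale groupoids and their C*-algebras}, Int. Math. Res. Not. IMRN (2022), 8420--8471.

\bibitem{MU} A. Marks and S. Unger, \emph{Baire measurable paradoxical decompositions via matchings}, Adv. Math. \textbf{289} (2016), 397--410.

\bibitem{OpenAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, OpenAI Math Release preprint, 23 September 2026.

\bibitem{Ozawa} N. Ozawa, \emph{Proximality and selflessness for group C*-algebras}, arXiv:2508.07938.

\bibitem{Robert} L. Robert, \emph{Selfless C*-algebras}, Adv. Math. \textbf{478} (2025), 110409.

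\bibitem{RobertComparison} L. Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{RS} M. R\o rdam and A. Sierakowski, \emph{Purely infinite C*-algebras arising from crossed products}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 273--293.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear C*-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{Tits} J. Tits, \emph{Sur le groupe des automorphismes d'un arbre}, in Essays on Topology and Related Topics, Springer, 1970, 188--211.

\bibitem{Vig} I. Vigdorovich, \emph{Selfless reduced C*-algebras of linear groups}, Proc. Lond. Math. Soc. (3) \textbf{133} (2026), e70180.

\bibitem{Villadsen} J. Villadsen, \emph{Simple C*-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998), 110--116.

\end{thebibliography}
\end{document}
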